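# Navier–Stokes regularity in endpoint critical Besov spaces, and a double-logarithmic blow-up rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$, we prove that a classical Navier–Stokes solution that stays bounded in $\dot B^{-1}_{\infty,q}(\mathbb R^d)$, $q<\infty$, cannot blow up. This extends the theorems of Escauriaza–Seregin–Šverák, Dong–Du and Gallagher–Koch–Planchon to the endpoint $p=\infty$. The method also improves Tao's triple-logarithmic blow-up rate for the $L^3(\mathbb R^3)$ norm to a double logarithm, and removes one logarithm from Palasek's rate in higher dimensions. All these results follow from a regularity criterion requiring smallness at only one time and one scale.

## 1. Results

Consider
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\qquad \operatorname{div}u=0\qquad\text{on }\mathbb R^d,\quad d\ge3 .$$
A solution is *classical* if it is smooth in time with values in every $H^k(\mathbb R^d)$. For $d<p\le\infty$ and $1\le q\le\infty$, we use the heat-flow norm of the critical space $\dot B^{-1+d/p}_{p,q}$:
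$$\|f\|_{p,q}=\Big\|\,r^{1-d/p}\|e^{r^2\Delta}f\|_{L^p}\Big\|_{L^q((0,\infty),\,dr/r)} .$$
These spaces increase with $p$ and $q$, and $L^d\subset \dot B^{-1+d/p}_{p,d}$. The space $\dot B^{-1}_{\infty,\infty}$ is the largest critical space. We write $\exp_k$ and $\log_k$ for $k$-fold iterates.

### Previous results

The following is the state of the art as I know it. References are cited from memory.

* Boundedness in $L^d$ prevents blow-up. This is due to Escauriaza, Seregin and Šverák [ESS] for $d=3$ and to Dong and Du [DD] for $d\ge4$.
* For $d=3$, Gallagher, Koch and Planchon [GKP] extended this to $\dot B^{-1+3/p}_{p,q}$ with $p,q<\infty$. K. Li and B. Wang treated higher dimensions. Seregin and Albritton showed, for $L^3$ and for these three-dimensional Besov spaces respectively, that the norm tends to infinity at a blow-up time.
* For $p=\infty$, regularity was known under additional hypotheses, such as small jumps in time [CS]. The Cauchy problem is ill-posed in these spaces (Bourgain–Pavlović, Yoneda, B. Wang). Moreover, their elements need not decay at infinity, and the argument of [ESS] relies on such decay.
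* Tao [T] proved $\|u(t)\|_\infty\le t^{-1/2}\exp_3(A^C)$ when $\|u\|_{L^\infty_tL^3_x}\le A$. Palasek obtained $\exp_2$ under axial symmetry [P1], and $\exp_4$ for $L^d$, $d\ge4$ [P2].
* Under a bound $M$ in weak $L^3$, Barker and Prange [BP] proved a localized logarithmic lower bound for $\int|u|^3$ near a singularity, with constant $1/\exp_2(M^C)$. Hu, Nguyen, Nguyen and Zhang obtained triple-exponential estimates involving Besov norms with $p<\infty$.

### New results

Set
$$k=k(d,p)=\begin{cases}1,& d=3,\ p<\infty,\\ 2,& d=3,\ p=\infty,\ \text{ or }\ d\ge4,\ p<\infty,\\ 3,& d\ge4,\ p=\infty.\end{cases}$$

**Theorem 1.** Let $d\ge3$, $d<p\le\infty$ and $M\ge2$. Put $\eta=1/\exp_k(M^C)$, with $C=C(d,p)$ sufficiently large. Let $u$ be classical on $[0,T]$ with $\sup_t\|u(t)\|_{p,\infty}\le M$. If
$$r\|e^{r^2\Delta}u(T)\|_\infty\le\eta\quad\text{for a single } r\in(0,\eta\sqrt T\,],$$
then $\|u(T)\|_\infty\le1/r$.

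**Corollary 2.** Let $d<p\le\infty$, $q<\infty$ and $A\ge2$. If $u$ is classical on $[0,T]$ and $\sup_t\|u(t)\|_{p,q}\le A$, then
$$\|u(t)\|_\infty\le t^{-1/2}\exp_{k+1}(A^C),\qquad C=C(d,p,q).$$
If a classical solution blows up at $T_*<\infty$, then for some $c=c(d,p,q)>0$,
$$\limsup_{t\uparrow T_*}\frac{\|u(t)\|_{p,q}}{\big(\log_{k+1}\frac1{T_*-t}\big)^c}=\infty .$$

In particular, **boundedness in $\dot B^{-1}_{\infty,q}$ prevents blow-up for every $q<\infty$ and $d\ge3$**, and every blow-up in three dimensions satisfies
$$\boxed{\ \limsup_{t\uparrow T_*}\frac{\|u(t)\|_{L^3}}{\big(\log\log\frac1{T_*-t}\big)^c}=\infty .\ }$$

| Bounded norm | Previous bound | This paper |
|---|---|---|
| $L^3(\mathbb R^3)$ | $\exp_3$ | $\exp_2$ |
| $L^d(\mathbb R^d)$, $d\ge4$ | $\exp_4$ | $\exp_3$ |
| $\dot B^{-1}_{\infty,q}(\mathbb R^3)$ | regularity unknown | $\exp_3$ |
| $\dot B^{-1}_{\infty,q}(\mathbb R^d)$, $d\ge4$ | regularity unknown | $\exp_4$ |

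**Corollary 3.** Suppose a classical solution blows up at $T_*<\infty$ and $\sup_{t<T_*}\|u(t)\|_{p,\infty}\le M$, where $d<p\le\infty$. Then its weak limit $u(T_*)$ satisfies
$$r\|e^{r^2\Delta}u(T_*)\|_\infty\ge\eta\qquad\text{for every }0<r<\eta\sqrt{T_*}.$$
Moreover, for every $q<\infty$,
$$\liminf_{t\uparrow T_*}\frac{\|u(t)\|_{\infty,q}^q}{\log\frac1{T_*-t}}\ge\frac{\eta^q}2 .$$
The hypothesis holds, with $p=\infty$ and some $M$, for every Type I blow-up, meaning $\|u(t)\|_\infty\le A(T_*-t)^{-1/2}$.

For example, $u\in L^\infty_tBMO^{-1}$ together with $u(T_*)\in VMO^{-1}$ rules out blow-up. Boundedness in $\dot B^{-1}_{\infty,\infty}$ alone is not shown to prevent blow-up. That would exclude all Type I singularities.

### Method

As in [ESS] and [T], we apply Carleman inequalities to the vorticity. Those proofs need an exterior region or a wide annulus of regularity around the singular point. Finding the annulus costs an exponential, and for $p=\infty$ there is no reason for one to exist.

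We instead slide a moving barrier for $|u|$ until it first touches the solution. A Carleman inequality valid up to the edge of the barrier makes the vorticity extremely small near the contact point. Spatial unique continuation then shows that there was no contact.

## 2. Local estimates

Constants $c,C$ depend only on $d$ (and on $p,q$ where these appear) and may change between occurrences. An *$M$-solution* is a classical solution with $\sup_t\|u(t)\|_{\infty,\infty}\le M$, where $M\ge2$. This class is invariant under translations and under $u\mapsto\lambda u(\lambda x,\lambda^2t)$.

Write $H=\partial_t-\Delta$, $Q_\rho(x,t)=B_\rho(x)\times(t-\rho^2,t]$, and $\omega_{ij}=\partial_iu_j-\partial_ju_i$. The vorticity equation gives
$$|H\omega|\le C(|u||\nabla\omega|+|\nabla u||\omega|).\tag{1}$$

We use three standard facts.

**(F1)** The kernel of $e^{s\Delta}\mathbb P\operatorname{div}$, where $\mathbb P$ is the Leray projection, is bounded by $C(\sqrt s+|x|)^{-d-1}$.

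**(F2)** If $|u|\le a\le1/\rho$ on $Q_\rho$, then $|\nabla^ju|\le C_ja\rho^{-j}$ on $Q_{\rho/2}$. This is Serrin's interior estimate. It needs no pressure bound: $H\omega$ is a combination of second derivatives of $u\otimes u$, which gives interior $L^s$ bounds on $\omega$ for all $s<\infty$, and one then bootstraps.

**(F3)** For $\zeta\in C_c^\infty$ and $\zeta_\ell=\ell^{-d}\zeta(\cdot/\ell)$, an $M$-solution satisfies $|\zeta_\ell*u|\le C_\zeta M/\ell$.

Convolving $\Delta u_j=\partial_i\omega_{ij}$ with the Newtonian kernel cut off at radius $\ell$, and using (F3), gives
$$|u(x,t)|\le \frac{CM}\ell+C\int_{B_\ell(x)}\frac{|\omega(z,t)|}{|x-z|^{d-1}}\,dz.\tag2$$

Let $W(z)=\langle z\rangle^{-d-1}$, where $\langle z\rangle=(1+|z|^2)^{1/2}$. Define the scale-invariant quantities
$$E(x,t,r)=r^{2-d}\!\int|u(z,t)|^2\,W\Big(\frac{z-x}r\Big)dz,\qquad D(x,t,r)=r^{4-d}\!\int|\nabla u(z,t)|^2\,W\Big(\frac{z-x}r\Big)dz .$$
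Pointwise comparison of the weights gives the following.

* **(E1)** If $\lambda\ge2$, $|x-x'|\le\lambda r$ and $\lambda^{-1}\le r'/r\le\lambda$, then $E(x',t,r')\le\lambda^CE(x,t,r)$.
* **(E2)** If $r\le\ell$, the region $|z-x|\ge\ell$ contributes at most $C(r/\ell)^3E(x,t,\ell)$ to $E(x,t,r)$.
* **(E3)** If $r\le\ell$ and $X\subset B_\ell(x_0)$ is $r$-separated, then $\sum_{x\in X}E(x,t,r)\le C(\ell/r)^{d-2}E(x_0,t,\ell)$.

For $d=3$, boundedness of scaled energies under a $\dot B^{-1}_{\infty,\infty}$ bound is due to Seregin and Zhou [SZ]. We need the following version.

**Lemma 4.** An $M$-solution satisfies
$$r^2\partial_tE+D\le CM^2E.\tag3$$
If it is defined on $[t-r^2,t]$, then $E(x,t,r)\le CM^4$. In particular, if it is defined on $[-3,-1]$, then
$$\int_{-2}^{-1}D(x,t,1)\,dt\le CM^6.\tag4$$

*Proof.* Take $x=0$ and $r=1$. Let $g$ be the maximal function of $|u|+|\nabla u|$ over balls of radius at most $1$. Comparing $u$ with a mollification and using (F3), we get $|u|\le C\rho g+CM/\rho$ for $0<\rho\le1$. Also $|u|\le g$. Choosing $\rho=\sqrt{M/g}$ when $g\ge M$ (Hedberg's trick) gives $|u|^2\le CMg$ everywhere. Since $W$ is essentially constant on unit balls, the maximal theorem gives
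$$\int|u|^4W\le CM^2(D+E).\tag5$$

Put $f=u\cdot\nabla W=\operatorname{div}(uW)$. The energy identity is
$$E'+2D=\int|u|^2\Delta W+\int|u|^2f+2\int u_iu_j\,\mathcal R_i\mathcal R_jf,$$
where the $\mathcal R_i$ are Riesz transforms. For $\mathcal T=\mathcal R_i\mathcal R_j$,
$$z_l\mathcal Tf=\mathcal T(z_lf)+[z_l,\mathcal T]\operatorname{div}(uW).$$
Both $\mathcal T$ and $[z_l,\mathcal T]\operatorname{div}$ have symbols that are homogeneous of degree zero and smooth away from the origin. They are therefore bounded on $L^2$ with the $A_2$ weight $\langle z\rangle^{d-1}$. As $\langle z\rangle|f|\le C|u|W$,
$$\int|\mathcal Tf|^2W^{-1}\le C\int|u|^2W^2\langle z\rangle^{d-1}\le CE.$$
Hence
$$E'+2D\le CE+CE^{1/2}\Big(\int|u|^4W\Big)^{1/2}.\tag6$$
With (5), this proves (3).

Since $W$ is integrable, (5) also gives $E^2\le CM^2(D+E)$. Thus $E'\le CM^2E-cM^{-2}E^2$, which forces $E\le CM^4$ after unit time. Integrating (3) gives (4). ∎

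The next lemma is a form of local smoothing, in the spirit of Caffarelli–Kohn–Nirenberg, [DD] and Jia–Šverák.

**Lemma 5.** There is $K=M^C$ such that every $M$-solution on $[t,s]$ satisfies
$$\min\{1,r^2|u(x',s)|^2\}\le K\,E(x,t,r)$$
whenever $|x'-x|\le r$ and $r^2\le s-t\le9r^2$.

*Proof.* Move $(x',s)$ to $(0,0)$ and put $\mathcal E(\rho)=E(0,-\rho^2M^{-2},\rho)$. By scaling and (E1), it suffices to prove $\min\{1,|u(0,0)|^2\}\le M^Ca$, where $a=\mathcal E(1)$.

Let $t_0=-M^{-2}$. By (3),
$$\sup_{[t_0,0]}E(0,t,1)+\int_{t_0}^0D(0,t,1)\,dt\le Ca.$$
Write $u=U+v$ with $U=e^{(t-t_0)\Delta}u(t_0)$. On $B_1\times[t_0/2,0]$, Cauchy–Schwarz gives $|U|+|\nabla U|\le M^Ca^{1/2}$. Thus $\int_{t_0/2}^0\|v\|_{H^1(B_1)}^2\le M^Ca$. By Duhamel's formula and (F1),
$$\|v(t)\|_{L^1(B_1)}\le C\int_{t_0}^t(t-t')^{-1/2}E(0,t',1)\,dt'\le Ca.$$
Nash's inequality $\|v\|_{L^2}\le C\|v\|_{L^1}^\alpha\|v\|_{H^1}^{1-\alpha}$ on $B_1$, with $\alpha=2/(d+2)$, now yields
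$$\int_{t_0/2}^0\|v\|_{L^2(B_1)}^2\,dt\le M^Ca^{1+\alpha}.$$

Let $\theta\le1/2$. By (3), $\mathcal E(\theta)$ is at most $C$ times the average of $E(0,t,\theta)$ over $[2\theta^2t_0,\theta^2t_0]$. Use $u=U+v$ in $B_1$ and (E2) outside $B_1$ to obtain
$$\mathcal E(\theta)\le M^C(\theta^2a+\theta^{-d}a^{1+\alpha}).$$
Choose first $\theta$, then $a_0$, as negative powers of $M$ so that the right side is at most $\theta^{3/2}a$ whenever $a\le a_0$.

If $a>a_0$, there is nothing to prove. Otherwise iteration gives $\mathcal E(\theta^j)\le\theta^{3j/2}a$. By (3) and (E1),
$$E(0,t,\sqrt{|t|})\le M^C|t|^{3/4}a\qquad(t_0\le t<0).$$
Finally, Duhamel's formula gives
$$|u(0,0)|\le M^Ca^{1/2}+C\int_{t_0}^0|t|^{-3/2}E(0,t,\sqrt{|t|})\,dt\le M^Ca^{1/2}.\qquad∎$$

## 3. Carleman inequalities

Let $f$ be smooth and compactly supported in $\mathbb R^d\times(-\infty,T]$. Let $\varphi,m$ be real and smooth near its support. Put
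$$w=e^\varphi f,\qquad \mu=\varphi_t+|\nabla\varphi|^2,\qquad \mathcal Q=\mu_t+2\nabla\varphi\cdot\nabla\mu .$$
Then $e^\varphi Hf=\mathcal Sw+\mathcal Aw$, where $\mathcal S=-\Delta-\mu$ and $\mathcal A=\partial_t+2\nabla\varphi\cdot\nabla+\Delta\varphi$. Integration by parts gives
$$2\iint \mathcal Sw\cdot\mathcal Aw=\iint\Big(4\nabla^2\varphi(\nabla w,\nabla w)+(\mathcal Q-\Delta^2\varphi)|w|^2\Big)+\int_{t=T}\big(|\nabla w|^2-\mu|w|^2\big).$$
Add the integral of $|\mathcal Sw|^2\ge mw\cdot\mathcal Sw-\frac14m^2|w|^2$ and integrate by parts again:
$$\begin{aligned}\iint e^{2\varphi}|Hf|^2+\int_{t=T}\mu|w|^2\ \ge{}&\iint\big(4\nabla^2\varphi+mI\big)(\nabla w,\nabla w)\\&+\iint\Big(\mathcal Q-m\mu-\Delta^2\varphi-\tfrac12\Delta m-\tfrac14m^2\Big)|w|^2.\end{aligned}\tag7$$

We use two weights. The first is almost linear in a function $\psi$, with enough extra convexity near $\{\psi=0\}$ to absorb a large drift there.

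**Lemma 6.** There is $P=P(d)\ge4$ with the following property. For $S,\Theta>0$ and $0<T\le1$, let
$$\psi=t^2(S-|x|^2)-\Theta,\qquad \Sigma=\{0<t\le T,\ \psi\ge P\},$$
$$\varphi=\frac{\psi-\sqrt\psi}{32},\qquad m=\frac12+\frac{t^4|x|^2}{32\,\psi^{3/2}} .$$
On $\Sigma$, $\mu$ is comparable to $(\psi+\Theta)/t+t^4|x|^2$. Every smooth $f$ supported in $\Sigma$ satisfies
$$\iint e^{2\varphi}m\big(|\nabla f|^2+\mu|f|^2\big)\le C\iint e^{2\varphi}|Hf|^2+C\int_{t=T}e^{2\varphi}\mu|f|^2 .$$

*Proof.* Write $\varphi=F(\psi)$. Then $\frac1{64}\le F'\le\frac1{32}$, and $m=\frac12+n$ with $n=F''|\nabla\psi|^2$. We have
$$\psi_t=\frac{2(\psi+\Theta)}t,\qquad\psi_{tt}=\frac{\psi_t}t,\qquad\nabla\psi_t=\frac2t\nabla\psi,\qquad\nabla^2\psi=-2t^2I .$$
Since $\mu=F'\psi_t+F'^2|\nabla\psi|^2$, the assertion about $\mu$ follows. In particular, $\mu\ge c(P+|\nabla\psi|^2)$.

Direct calculation gives
$$\mathcal Q=F''\big(\psi_t+2F'|\nabla\psi|^2\big)^2+\frac{F'\psi_t}t+8F'^2|\nabla\psi|^2\Big(\frac1t-t^2F'\Big).$$
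The first term is at least $4n\mu$, and the other two sum to at least $\mu$. Hence $\mathcal Q-m\mu\ge m\mu$. Also $4\nabla^2\varphi\ge-\frac14I$, so $4\nabla^2\varphi+mI\ge\frac m2I$.

The remaining terms satisfy
$$|\Delta^2\varphi|+|\Delta m|\le C\big(\psi^{-2}n|\nabla\psi|^2+\psi^{-1}n+\psi^{-3/2}\big)\le CP^{-1}m\mu,\qquad m^2\le CP^{-1}m\mu .$$
For large $P$, the right side of (7) is thus at least $\frac12\iint m(|\nabla w|^2+\mu|w|^2)$. Conclude using $e^{2\varphi}|\nabla f|^2\le2|\nabla w|^2+2\mu|w|^2$. ∎

The second weight gives a standard propagation of smallness. We include the proof to track the constants.

**Lemma 7.** Let $\Lambda\ge2$ and $\Lambda^{-1}\le\rho\le a\le\Lambda$. Let $I$ be a closed interval with $4/\Lambda\le|I|\le1$, and let $I'$ be $I$ shortened by $1/\Lambda$ at each end. Suppose that on $B_{4a}\times I$,
$$|Hf|\le\Lambda(|f|+|\nabla f|),\qquad|f|+|\nabla f|+|\nabla^2f|+|\partial_tf|\le\Lambda .$$
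If $|f|\le e^{-G}$ on $B_\rho\times I$ and $G\ge\Lambda^C$, then $|f|\le e^{-cG\rho/a}$ on $B_a\times I'$.

*Proof.* Choose $0\le\beta(t)\le2/\rho$, equal to $2/\rho$ within $1/(4\Lambda)$ of the ends of $I$, and zero at distance at least $1/(2\Lambda)$ from them. Choose a cutoff $\chi$ supported in $\{\rho/2<|x|<4a\}\times\operatorname{int}I$, equal to $1$ when $3\rho/4\le|x|\le3a$ and $\operatorname{dist}(t,\partial I)\ge1/(4\Lambda)$. Their derivatives up to order two can be bounded by $\Lambda^C$.

In (7), take
$$\lambda=G\rho/4,\qquad\varphi=\lambda(|x|^{-1}-\beta(t)),\qquad m=6\lambda|x|^{-3}.$$
Then $\mu=\lambda^2|x|^{-4}-\lambda\beta'$, $\mathcal Q=8\lambda^3|x|^{-7}-\lambda\beta''$, and $4\nabla^2\varphi+mI\ge2\lambda|x|^{-3}I$. The coefficient of $|w|^2$ is $2\lambda^3|x|^{-7}+O(\Lambda^C\lambda^2)$. As $\lambda$ exceeds a large power of $\Lambda$,
$$\iint e^{2\varphi}|H(\chi f)|^2\ge\Lambda^{-C}\iint e^{2\varphi}\big(\lambda|\nabla(\chi f)|^2+\lambda^3|\chi f|^2\big).$$
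The terms from the differential inequality are absorbed, leaving only terms containing derivatives of $\chi$.

In the inner transition region, interpolation gives $|f|+|\nabla f|\le\Lambda^Ce^{-G/2}$, while $\varphi\le G/2$. In the outer transition region, $\varphi\le\lambda/(3a)$. In the temporal transition regions, $\varphi\le0$. Therefore
$$\iint e^{2\varphi}|\chi f|^2\le\Lambda^Ce^{2\lambda/(3a)}.$$
Where $\rho\le|x|\le2a$ and $\beta=0$, we have $\chi=1$ and $\varphi\ge\lambda/(2a)$. Together with the hypothesis on $B_\rho$, this gives
$$\iint_{B_{2a}\times\{\beta=0\}}|f|^2\le\Lambda^Ce^{-\lambda/(3a)}.$$
The space-time Lipschitz bound on $f$ converts this into the stated pointwise bound. ∎

## 4. Unique continuation without a pointwise bound

**Lemma 8.** There is $C_0=C_0(d)\ge1$ with the following property. Let $L\ge M$, and let $u$ be an $M$-solution on $[-L^{C_0},0]$. Suppose $|\omega|\le e^{-G}$ on $B_1\times[-2,-1]$, where
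$$G\ge L^{C_0}\quad(d=3),\qquad G\ge\exp(L^{C_0})\quad(d\ge4).$$
Then $|u(x,0)|\le1/L$ for $|x|\le L$.

*Proof.* We choose $\ell$, $\delta^{-1}$ and $\Lambda$, in this order, as large fixed powers of $L$. The constant $C_0$ is chosen last.

Let $s=2d/(d+2)$, $t\in[-2,-1]$ and $|x|\le L$. By Lemma 5 and (E1), $\min\{1,|u(x,0)|^2\}\le L^CE(0,t,1)$. Estimate this energy outside $B_\ell$ by (E2) and Lemma 4. Inside $B_\ell$, use (2) and the Hardy–Littlewood–Sobolev inequality. The result is
$$\min\{1,|u(x,0)|^2\}\le L^C\big(\ell^{-2}+\|\omega(t)\|_{L^s(B_{2\ell})}^2\big).$$
For $\ell$ a large power of $L$, it therefore suffices to find one $t\in[-2,-1]$ with
$$\|\omega(t)\|_{L^s(B_{2\ell})}\le1/\ell.\tag8$$
By Lemma 4, there is $t_1\in[-7/4,-5/4]$ with $\|u(t_1)\|_{H^1(B_{20\ell})}\le\ell^C$.

*Case $d=3$.* For $|x|\le10\ell$, Hölder's inequality, Sobolev embedding and (E2) give
$$E(x,t_1,\delta)\le C\delta\|u(t_1)\|_{L^6(B_1(x))}^2+C\delta^3M^4\le\ell^C\delta .$$
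Choose $\delta$ to make this less than $1/K$. By Lemma 5, $|u|\le1/\delta$ on $B_{10\ell}\times[t_1+\delta^2,t_1+9\delta^2]$.

By (1) and (F2), Lemma 7 applies to $\omega$ with $\rho=1$, $a=2\ell$ and $I=[t_1+2\delta^2,t_1+9\delta^2]$. Thus $|\omega|\le e^{-cG/\ell}$ on $B_{2\ell}$ at time $t_1+5\delta^2$. This proves (8).

*Case $d\ge4$.* We propagate smallness along thin regular regions, an idea also used in [P2]. Let
$$\mathcal B=\{x\in B_{2\ell}:E(x,t_1-5\delta^2,\delta)\ge1/K\}.$$
By (E3) and Lemma 4, $\mathcal B$ is covered by at most $\ell^C\delta^{2-d}$ balls of radius $\delta$.

Let $Z$ be the set of $x\in B_{2\ell}\setminus B_{1/2}$ for which the segment from $x/(2|x|)$ to $x$ meets $\mathcal B$. Each relevant covering ball subtends a solid angle at most $C\delta^{d-1}$. Hence $|Z|\le\ell^C\delta$, and we can choose $\delta$ so that
$$\|\omega(t_1)\|_{L^s(Z)}\le|Z|^{1/d}\|\omega(t_1)\|_{L^2(B_{2\ell})}\le1/(2\ell).$$

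Let $x\in B_{2\ell}\setminus(B_{1/2}\cup Z)$. For each $x'$ on its segment, Lemma 5 gives $|u|\le1/\delta$ on $B_\delta(x')\times[t_1-4\delta^2,t_1+4\delta^2]$. Using (1) and (F2), apply Lemma 7 with $\rho=\delta/16$ and $a=\delta/8$ at successive points of the segment, spaced at most $\delta/16$ apart. Start with $I=[t_1-3\delta^2,t_1+3\delta^2]$.

There are $n\le C\ell/\delta$ steps. If $\Lambda\ge n/\delta^2$, the last time interval still contains $t_1$. Each step multiplies the exponent by a fixed constant $c>0$, so $|\omega(x,t_1)|\le\exp(-c^nG)$. For large $C_0$ we have $c^nG\ge\Lambda^C$, which justifies every step. Together with the hypothesis on $B_1$, this proves (8). ∎

## 5. A barrier that cannot be touched

A small constant $\varepsilon=\varepsilon(d)\in(0,1)$ is fixed in Step 3 below. From now on, $M$ exceeds a sufficiently large constant. Put $C_1=6C_0$ and
$$\Gamma_*=M^{C_1}\quad(d=3),\qquad\Gamma_*=\exp(M^{C_1})\quad(d\ge4).$$
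For $V\ge1$, define
$$b(y)=\max\{\varepsilon,\ V(1+Vy)^{-3/4}\}\quad(y\ge0),\qquad y_V=\varepsilon^{-4/3}V^{1/3}.$$
The function $b$ is continuous and nonincreasing. It satisfies $b(0)=V$, $b(y/2)\le2b(y)$, and $b(y)=\varepsilon$ for $y\ge y_V$.

We consider parameters satisfying
$$0<\tau\le T\le1,\qquad\tau^2V\ge M^{C_1},\qquad\Gamma:=\frac{\tau^3R}V\ge\Gamma_*,\qquad\log R\le M\Gamma.\tag9$$
These conditions imply $M\le V\le R$ and $y_V\le V\tau/4$.

**Proposition 9.** Assume (9), and put
$$y(x,t)=R+Vt-|x|,\qquad\Omega=\{0\le t\le T,\ y\ge0\}.$$
Let $u$ be an $M$-solution on $[-1,T]$ such that

1. $|u|\le b(y)$ on $\Omega$;
2. $\|e^{h^2\Delta}u(T)\|_\infty\le h$ for some $0<h\le e^{-R^2}$.

Then $|u|<b(y)$ at every point of $\Omega$ with $t\ge\tau$.

*Proof.* Fix such a point $(x_*,t_*)$, and let $y_*=y(x_*,t_*)$.

**Step 1: a weight tangent to the barrier at time $t_*$.** Let $\varrho(t)=R+Vt$ and $\varrho_*=\varrho(t_*)$. In Lemma 6, take
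$$S=\varrho_*^2+\varrho_*Vt_*\le6R^2,\qquad\Theta=\varrho_*Vt_*^3\ge V^2.$$
Expanding gives the identity
$$\frac\psi{t^2}=y\,(\varrho(t)+|x|)-V^2(t-t_*)^2-\varrho_*Vt_*\,g(t/t_*),\qquad g(s)=\frac{(1-s)^2(1+2s)}{s^2}.\tag{10}$$
Thus $\Sigma\subset\Omega$, and $\psi\le4t^2Ry$ on $\Sigma$. Since $g\ge1$ on $(0,1/2]$,
$$y\ge V\tau/2\ge y_V\qquad\text{on }\Sigma\cap\{t\le t_*/2\}.\tag{11}$$

Suppose now that $t_*-2V^{-2}\le t\le t_*$ and $Vy\ge1$. Since $g(s)\le8(1-s)^2$ on $[1/2,1]$, (10) gives
$$\psi/t^2\ge Ry-4V^{-2}-64RV^{-3}/\tau\ge Ry/2 .$$
At these points, therefore,
$$\psi\ge\Gamma Vy/8.\tag{12}$$

**Step 2: the coefficients and the final data.** At $(x,t)\in\Sigma$, let $\rho=\frac14\min\{y,V^{-1},\sqrt t\}$. On $Q_\rho(x,t)$, the function $y$ is at least half its value at $(x,t)$. Hence $|u|\le2b(y(x,t))\le1/\rho$ there.

We claim that $\rho^{-2}\le C\mu\le CR^2$. The upper bound, and the bound $t^{-1}+V^2\le C\mu$, follow from the description of $\mu$ in Lemma 6. If $y\le1/V$, then $|x|\ge R/2$, so
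$$1/y\le4t^2R/\psi\le8t^2|x|\le C\sqrt\mu.$$
This proves the claim. By (F2) and (1),
$$|H\omega|\le Cb(y)\big(|\nabla\omega|+\sqrt\mu\,|\omega|\big)\qquad\text{on }\Sigma,\tag{13}$$
and, for every $(x,t)\in\Sigma$,
$$\sum_{j\le3}|\nabla^ju|+|\partial_t\omega|\le R^C\qquad\text{on }Q_{c/R}(x,t).\tag{14}$$

If $b(y)>\varepsilon$ at a point of $\Sigma$, then $y<y_V$. So $|x|\ge R/2$, and $t\ge\tau/2$ by (11). At such a point,
$$m\ge\frac{ct^4R^2}{(t^2Ry)^{3/2}}\ge c\Gamma^{1/2}V^{1/2}y^{-3/2}\ge c\Gamma^{1/2}b(y)^2 .$$
Since $m\ge1/2$ everywhere, it follows that
$$b(y)^2\le C(\varepsilon^2+\Gamma^{-1/2})\,m\qquad\text{on }\Sigma.\tag{15}$$
The constants in (13) and (15) do not depend on $\varepsilon$.

Next let $(x,T)\in\Sigma$. On a ball of radius $c/R$ about $x$, with a smaller $c$,
$$|u(T)-e^{h^2\Delta}u(T)|\le R^Ch.$$
For the near part of the convolution, this follows from (14). For $|z|\ge c/R$, the heat kernel is at most $Ch|z|^{-d-1}\le R^ChW(z)$, and Lemma 4 bounds the far part.

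By hypothesis 2, $|u(T)|\le R^Ch$ on that ball. Interpolating with (14),
$$|\omega(x,T)|^2\le R^Ch\le R^Ce^{-R^2}.\tag{16}$$

**Step 3: the vorticity is small.** Apply Lemma 6 to $f=\chi(\psi)\omega$, where $\chi=0$ on $(-\infty,P]$ and $\chi=1$ on $[2P,\infty)$. By (13) and (14),
$$|Hf|\le Cb(y)\big(|\nabla f|+\sqrt\mu\,|f|\big)+R^C\mathbf 1_{\{P\le\psi\le2P\}}.$$
Fix $\varepsilon(d)$ small enough that, by (15), the first term is absorbed for large $M$. On the support of the second term, $e^{2\varphi}\le C$. The boundary term is at most $R^C$, by (16) and $2\varphi\le S/16\le R^2$. Hence
$$\iint_{\Sigma\cap\{\psi\ge2P\}}e^{\psi/32}|\omega|^2\le R^C .$$

At a point $(x,t)$ with $\psi\ge3P$, integrate over a backward space-time box of side $R^{-C}\min\{1,|\omega(x,t)|\}$. By (14), $|\omega|\ge\frac12|\omega(x,t)|$ on this box, and $\psi$ varies by at most $1$. This gives $|\omega(x,t)|\le R^Ce^{-c\psi(x,t)}$.

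Set $Y=M^5$. Using (12) and $\log R\le M\Gamma$, we conclude that
$$|\omega|\le e^{CM\Gamma-c\Gamma Vy}\le\min\{e^{-\Gamma},(Vy)^{-2}\}\quad\text{if }\ Vy\ge Y,\ \ t_*-2V^{-2}\le t\le t_*.\tag{17}$$

**Step 4: there is no contact.** Suppose first that $Vy_*\ge2Y$. By (17), $|\omega(\cdot,t_*)|\le4y_*^{-2}$ on $B_{y_*/2}(x_*)$. Then (2) gives
$$|u(x_*,t_*)|\le\frac{CM}{y_*}<\frac{(Vy_*)^{1/4}}{2y_*}\le b(y_*).$$

Suppose instead that $Vy_*<2Y$. Move from $x_*$ towards the origin by a distance $(Y+3)/V$, and call the resulting point $\bar x$. Then $Vy\ge Y$ on $B_{1/V}(\bar x)\times[t_*-2V^{-2},t_*]$. By (17), the $M$-solution
$$\tilde u(x,t)=V^{-1}u(\bar x+x/V,\ t_*+t/V^2),\qquad -V^2\le t\le0,$$
satisfies the hypotheses of Lemma 8 with $L=4Y\le M^6$ and $G=\Gamma$. Therefore
$$|u(x_*,t_*)|\le\frac V{4Y}<V(1+2Y)^{-3/4}\le b(y_*).\qquad∎$$

## 6. Proof of Theorem 1

Replacing $M$ by a fixed power, we may assume that $M$ is large and bounds both $\|u(t)\|_{p,\infty}$ and $\|u(t)\|_{\infty,\infty}$. We will find a number $R_1$, with
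$$R_1\le M^C\Gamma_*\quad(p<\infty),\qquad R_1=e^{M\Gamma_*}\quad(p=\infty),$$
for which the following holds.

**Claim.** Let $h=e^{-2R_1^2}$. If $u$ obeys these bounds on $[1-h^{-2},1]$ and $\|e^{h^2\Delta}u(1)\|_\infty\le h$, then $\|u(1)\|_\infty\le R_1$.

The Claim implies Theorem 1 with $\eta=h^2$. Indeed, take $r/h$ as the unit of length and move $T$ to $1$. The hypotheses of the theorem give those of the Claim, and $R_1\le1/h$ gives the conclusion. In each case $h^{-2}\le\exp_k(M^C)$, and the theorem remains true when $\eta$ is decreased.

### 6.1. The case $p<\infty$: sliding a half-space

Let
$$\mathcal X=\{x:|u(x,t)|\ge\varepsilon\text{ for some }t\in[0,1]\}.$$
We first show that every $1$-separated subset of $\mathcal X$ has at most $N$ points, for an integer $1\le N\le M^C$.

If $x\in\mathcal X$, Lemma 5 gives $E(x,t,1)\ge\varepsilon^2/K$ for all $t\in[-2,-1]$. Since $W(z+z')\le C\langle z'\rangle^{d+1}W(z)$, for $\delta\le1$ we have
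$$\int|u-e^{\delta^2\Delta}u|^2\,W(z-x)\,dz\le C\delta^2D(x,t,1).$$
Choose $\delta=M^{-C}$ sufficiently small. By (4) and Hölder's inequality,
$$\int_{-2}^{-1}\!\!\int|e^{\delta^2\Delta}u|^p\,W(z-x)\,dz\,dt\ge M^{-C}.$$
Sum over a $1$-separated set and use $\|e^{\delta^2\Delta}u\|_{L^p}\le M\delta^{d/p-1}$. This proves the bound on $N$.

Set
$$\tau=\frac1{2N+1},\qquad V=M^{C_1}\tau^{-2},\qquad R_1=R=\Gamma_*V\tau^{-3}.$$
Then (9) holds for every $T\in[\tau,1]$. Suppose, for a contradiction, that $|u(x_0,1)|\ge V$ for some $x_0$. The compact set
$$\mathcal Z=\{(x,t,\sigma):0\le t\le1,\ 0\le\sigma\le y_V,\ |u(x,t)|\ge b(\sigma)\}$$
then contains $(x_0,1,0)$.

For $j=0,\dots,N$, let $(x^j,t^j,\sigma^j)$ maximize $x_1+Vt-\sigma$ over $\mathcal Z\cap\{t\ge2j\tau\}$. Call the maximum $a_j$. It is nonincreasing in $j$.

If $t^j<(2j+1)\tau$ for every $j$, then for $i<j$,
$$x^i_1-x^j_1\ge V(t^j-t^i)-y_V\ge V\tau/2>1.$$
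This gives $N+1$ separated points of $\mathcal X$, which is impossible. So fix $j$ with $t^j\ge t_0+\tau$, where $t_0=2j\tau$.

Put $\tilde y=x_1+Vt-a_j$. By maximality, $|u(x,t)|<b(\sigma)$ whenever $t\in[t_0,1]$, $\sigma\in[0,y_V]$ and $\sigma<\tilde y$. By continuity,
$$|u|\le b(\tilde y)\qquad\text{on }\{t_0\le t\le1,\ \tilde y\ge0\}.$$
Inscribe an expanding ball in this moving half-space by setting
$$x_c=x^j+\big(R+V(t^j-t_0)-\sigma^j\big)e_1,\qquad y=R+V(t-t_0)-|x-x_c|.$$
Then $y\le\tilde y$ everywhere, and $y(x^j,t^j)=\sigma^j$. Since $b$ is nonincreasing, Proposition 9 applies after a translation, with $T=1-t_0$. It gives $|u(x^j,t^j)|<b(\sigma^j)$, contradicting the definition of $\mathcal Z$.

Thus $\|u(1)\|_\infty\le V\le R_1$.

### 6.2. The case $p=\infty$: expanding a ball

Here we have no bound on the number of concentration points. We find one ball on which $u$ is small and enlarge it repeatedly. Put
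$$\kappa=\frac1{128\Gamma_*},\qquad R_0=64M^{C_1}\Gamma_*,\qquad R_1=e^{M\Gamma_*}.$$

**Lemma 10.** Let $R_0\le R\le R_1$. Let $v$ be an $M$-solution on $[-1,1]$ with $\|e^{s^2\Delta}v(1)\|_\infty\le s$ for some $0<s\le e^{-R_1^2}$. If $|v|<\varepsilon$ on $\overline B_R\times[0,1]$, then $|v|<\varepsilon$ on $\overline B_{(1+\kappa)R}\times[3/4,1]$.

*Proof.* Let $V=R/(16\Gamma_*)$. For $a\in[R-V,R-V/2]$, put
$$y_a=a+Vt-|x|,\qquad\Omega_a=\{0\le t\le1,\ y_a\ge0\}.$$
Condition (9) holds with radius $a$, $\tau=1/2$ and $T=1$.

Consider the set of $a$ for which $|v|<b(y_a)$ throughout $\Omega_a$. It contains $R-V$, and it is relatively open by compactness.

It is also closed. At a limit value $a$, continuity gives $|v|\le b(y_a)$ on $\Omega_a$. For $t\le1/2$ the inequality is strict, because that part of $\Omega_a$ lies over $\overline B_R$. For $t\ge1/2$ it is strict by Proposition 9.

Hence the set contains $a=R-V/2$. For this $a$, if $t\ge3/4$ and $|x|\le R+V/8=(1+\kappa)R$, then $y_a\ge V/8\ge y_V$. So $|v|<b(y_a)=\varepsilon$ there. ∎

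To prove the Claim, fix $x_0$ and let $\ell=M^{C_2}R_0$, with $C_2=C_2(d)$ large. The ball $B_\ell(x_0)$ contains an $R_0$-separated set with at least $c(\ell/R_0)^d$ points. By (E3) and Lemma 4, one of them, $x_c$, satisfies
$$E(x_c,-R_0^2,R_0)\le CM^4(R_0/\ell)^2<1/K.$$
By Lemma 5, $|u|\le1/R_0<\varepsilon$ on $\overline B_{R_0}(x_c)\times[0,1]$.

Let $J=\lceil2\kappa^{-1}C_2\log M\rceil$. For large $M$,
$$(1+\kappa)^JR_0\ge\ell,\qquad4^JR_0\le e^{C\Gamma_*\log M}\le R_1.$$
For $0\le j\le J$, define
$$v_j(x,t)=2^{-j}u\big(x_c+2^{-j}x,\ 1-4^{-j}(1-t)\big).$$
Each $v_j$ satisfies the final-time hypothesis of Lemma 10 with $s=2^jh\le e^{-R_1^2}$. The radii $r_j=2^j(1+\kappa)^jR_0$ all lie in $[R_0,R_1]$. By induction, Lemma 10 gives
$$|v_j|<\varepsilon\qquad\text{on }\overline B_{r_j}\times[0,1].$$
For $j=J$, this ball contains $2^J(x_0-x_c)$. Therefore $|u(x_0,1)|\le2^J\le R_1$. As $x_0$ was arbitrary, this proves the Claim and Theorem 1. ∎

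## 7. Proofs of the corollaries

Apply Theorem 1 on $[0,t]$. It gives
$$r\|e^{r^2\Delta}u(t)\|_\infty>\eta\qquad\text{whenever }\ \|u(t)\|_\infty^{-1}<r\le\eta\sqrt t.\tag{18}$$
Integrating the $q$-th power against $dr/r$ yields
$$\|u(t)\|_{\infty,q}^q\ge\eta^q\log\big(\eta\sqrt t\,\|u(t)\|_\infty\big).\tag{19}$$
We also use Leray's lower bound at a finite blow-up time:
$$\|u(t)\|_\infty\ge c(T_*-t)^{-1/2}.\tag{20}$$

**Proof of Corollary 2.** Both $\|u\|_{p,\infty}$ and $\|u\|_{\infty,q}$ are at most $CA$. By (19) with $M=CA$,
$$\sqrt t\,\|u(t)\|_\infty\le\eta^{-1}\exp\big((CA/\eta)^q\big)\le\exp_{k+1}(A^C).$$
If $u$ blows up at $T_*$, comparison with (20) gives, for $t$ near $T_*$,
$$\sup_{s\le t}\|u(s)\|_{p,q}\ge\Big(\log_{k+1}\frac1{T_*-t}\Big)^{2c}$$
for some $c>0$. The norm is bounded on compact subintervals of $[0,T_*)$, so the stated limit superior is infinite. The $L^d$ statements follow by taking $(p,q)=(2d,d)$. ∎

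**Proof of Corollary 3.** Fix $r>0$. By the equation and the energy bound, $t\mapsto e^{r^2\Delta}u(t)$ is Lipschitz with values in $L^\infty$. It therefore converges uniformly to $e^{r^2\Delta}u(T_*)$ as $t\uparrow T_*$. Passing to the limit in (18), using (20), proves the first assertion. The second follows from (19) and (20).

Finally, assume $\|u(t)\|_\infty\le A(T_*-t)^{-1/2}$, and let $r^2\le T_*$. For $t\le T_*-r^2$, we have $E(x,t,r)\le CA^2$. For later times, (6) gives
$$\partial_tE\le C\big(r^{-2}+r^{-1}\|u(t)\|_\infty\big)E,$$
so $E\le CA^2e^{CA}$. Since $r|e^{r^2\Delta}u(x,t)|\le CE(x,t,r)^{1/2}$, this controls all scales $r^2\le T_*$. For larger $r$, use
$$r\|e^{r^2\Delta}u(t)\|_\infty\le Cr^{1-d/2}\|u(0)\|_{L^2}.$$
Thus $\sup_{t<T_*}\|u(t)\|_{\infty,\infty}<\infty$. ∎
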